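\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hp}{\mathbb H}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Non-uniqueness for a doubly nonlinear system]{Non-uniqueness for the doubly nonlinear parabolic system with zero boundary values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Doubly nonlinear system, non-uniqueness, self-similar solution, Evans function}
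\subjclass[2020]{Primary 35K51; Secondary 35A02, 35K92, 35C06}

\begin{abstract}
We show that the Cauchy--Dirichlet problem for the system
\[
 \partial_t\big(|u|^{q-1}u\big)=\div\big(|Du|^{p-2}Du\big)\quad\text{in }\Om\times(0,T)
\]
can have a continuum of bounded strong solutions. There is no source term, the lateral boundary values are zero, and the initial value has any prescribed finite smoothness. Two components suffice, in every bounded domain of every dimension. The exponents form an open set which accumulates at the heat equation and in which every $p\in(1,2)$ and every $q>1$ occurs.
\end{abstract}
\maketitle

\section{Introduction}

The existence theory for the doubly nonlinear system
\begin{equation}\label{PDE}
 \partial_t\big(|u|^{q-1}u\big)=\div\big(|Du|^{p-2}Du\big),\qquad u:\Om\times(0,T)\to\R^N,
\end{equation}
goes back to Grange and Mignot \cite{GM} and Alt and Luckhaus \cite{AL}, and it leaves open whether the data determine the solution. With zero lateral values they do in three cases: for $q=1$ by monotonicity in $L^2$, for $p=2$ by monotonicity in $H^{-1}$, and for $N=1$ by Otto's $L^1$-contraction principle \cite{Otto}. For systems in which both terms are nonlinear, we know of no published proof or counterexample. We show in Theorem~\ref{thm:main} that \emph{uniqueness fails}. For an open set of exponents $1<p<2$, $q>1$, including exponents arbitrarily close to those of the heat equation, a single compactly supported $C^k$ initial value gives rise to a continuum of solutions. This happens for all $N\ge2$ and in every space dimension, including one.

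The obstacle to a counterexample is that \eqref{PDE} leaves only the initial value at our disposal. There are no coefficients or source terms to design. Nor do we exploit a weak notion of solution. Our solutions are bounded and both sides of \eqref{PDE} lie in $L^2$, a class in which scalar uniqueness is elementary.

We construct a self-similar solution that rotates rapidly in the target plane and prove that it is linearly unstable. The idea is to measure the profile against a length scale which varies from point to point. On that scale the linearized equation has almost constant coefficients on a long interval, and instability is reduced to a question about a polynomial of degree four. This polynomial factors in one way when $q=1$ and in an incompatible way when $p=2$. Instability must therefore occur between these two classical cases of uniqueness. We make no claim about the remaining exponents. In particular, Trudinger's case $q=p-1$ is not covered.

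For systems, \cite{AL} proves uniqueness when the elliptic part is linear. Uniqueness theorems and counterexamples for abstract doubly nonlinear equations are given in \cite{DS}. Recent work on existence and partial regularity includes \cite{SSSS} and \cite{Hynd}, and the former points out that uniqueness is delicate. In the scalar case, Otto's method has been extended to time-dependent boundary values for Trudinger's equation in \cite{ALP,AP}.

The passage from an unstable self-similar solution to non-uniqueness is the scheme of Jia and \v Sver\'ak \cite{JS}. It was carried out for the forced Navier--Stokes equations in \cite{ABC}, and related results for semilinear heat flows are in \cite{GGM,GHLL}. Closest to our setting is the computer-assisted theorem of Dahne and \v Sver\'ak \cite{DaS} on the complex Ginzburg--Landau equation, where the profiles also rotate. Spiraling profiles appear as well in Mooney's singular solutions \cite{Mooney}. That a long, absolutely unstable plateau creates unstable eigenvalues is a principle developed by Sandstede and Scheel \cite{SS}. We prove the version we need directly, without transversality assumptions at the ends of the plateau.

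\subsection*{Plan of the proof}
Write $a(\xi)=|\xi|^{p-2}\xi$ and $b(u)=|u|^{q-1}u$. Let us first see how uniqueness can be lost. The relative energy
\begin{equation}\label{eq:H}
 H(u,v):=\tfrac{q}{q+1}|u|^{q+1}-b(u)\cdot v+\tfrac1{q+1}|v|^{q+1}
\end{equation}
is non-negative and satisfies
\begin{equation}\label{eq:dH}
 \partial_tH=\partial_t\big(b(u)-b(v)\big)\cdot(u-v)-\partial_tv\cdot\big(b(u)-b(v)-Db(v)(u-v)\big).
\end{equation}
For two solutions with the same data, the first term has a non-positive spatial integral, and the second is at most $CH|\partial_tv|/|v|$. Thus $u=v$ if $|\partial_tv|\le C|v|$. Our self-similar solutions satisfy only $|\partial_tv|\le C|v|/t$. This allows a perturbation to grow out of zero like a power of $t$, but it bounds the power.

The rotating profiles depend on a small parameter $\eps$, the ratio of the expansion rate to the rotation rate. In Section~\ref{sec:profile} we describe them by an autonomous system, whose orbit stays near an equilibrium for a long time when $\eps$ is small. At this equilibrium the eigenvalue problem becomes $\dot X=A(\lambda)X$ with a constant $4\times4$ matrix. For large $\Re\lambda$, let $\sigma(\lambda)$ be the sum of its two leftmost eigenvalues. Proposition~\ref{prop:unstable} shows that, in the absence of unstable eigenvalues, $\sigma$ continues holomorphically to the right half-plane. Proposition~\ref{prop:exponents} provides exponents for which it does not.

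An unstable eigenvalue yields approximate solutions which separate like a fixed power of $t$. Following Grenier \cite{Grenier}, we correct them until their error is an arbitrarily high power of $t$. A localized form of \eqref{eq:dH}, Proposition~\ref{prop:shadow}, then places a true solution so close to each of them that the true solutions separate too.

\section{Preliminaries}

Let $\Om\subset\R^n$, $n\ge1$, be a non-empty bounded open set, let $T>0$, and put $\Om_T:=\Om\times(0,T)$. We assume $1<p<2$ and $q>1$, except in Section~\ref{sec:matrix}, and write
\[
 r:=\frac1{p-1},\qquad \kappa:=\frac{q+1}{r+1},\qquad \delta:=q-\kappa=\frac{qr-1}{r+1}.
\]
We use the matrices
\[
 J:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad P:=\begin{pmatrix}q&0\\0&1\end{pmatrix},\qquad [z]:=z_1I+z_2J\quad(z\in\R^2).
\]
To $z\in\R^2$ we associate
\[
 m:=|z|^{r-1}z,\qquad \tilde m:=(\kappa m_1,m_2),\qquad B:=D_zm .
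\]
The matrix $B$ is symmetric, with eigenvalues $|z|^{r-1}$ and $r|z|^{r-1}$. The Hermitian product on $\C^2$ is $\ip{\cdot,\cdot}$, and $\Hp:=\{\Re\lambda>0\}$. The notation $f\approx g$ means $cg\le f\le Cg$ with positive constants.

\subsection{Terminology}
\begin{definition}
Let $u_0\in L^\infty\cap W^{1,p}_0(\Om;\R^N)$. A \emph{strong solution} with initial value $u_0$ and zero lateral values is a map
\[
 u\in L^\infty(\Om_T;\R^N)\cap L^\infty(0,T;W^{1,p}_0(\Om;\R^N))
\]
such that $\partial_tb(u)\in L^2(\Om_T;\R^N)$, the system \eqref{PDE} holds in distributions, and $b(u)(0)=b(u_0)$.
\end{definition}
Here $b(u)\in C([0,T];L^2)$, so the last condition makes sense. Strong solutions are in particular weak solutions in the usual energy class.

\subsection{Similarity variables}
Given $\gamma\ge1$ and $\eps>0$, put $\theta:=p+\gamma(q+1-p)$ and
\begin{equation}\label{eq:sim}
 \rho=e^{\eps s},\qquad t=\frac{\rho^\theta}{\eps\theta},\qquad y=\frac{x_1}{\rho},\qquad v(x,t)=\rho^\gamma e^{sJ}V(y,s).
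\end{equation}
Then $\mathrm dt/\mathrm ds=\rho^\theta$, and $t\downarrow0$ corresponds to $s\to-\infty$. The chain rule gives
\begin{equation}\label{eq:P}
 \rho^\theta\big(\partial_tb(v)-\div a(Dv)\big)=\rho^{q\gamma}e^{sJ}\mathcal P(V),
\end{equation}
where
\[
 \mathcal P(V):=(\partial_s+J+\eps q\gamma-\eps y\partial_y)\,b(V)-\partial_y\,a(\partial_yV).
\]
A \emph{profile} is a solution $U:\R\to\R^2$ of $\mathcal P(U)=0$. Linearizing in the direction $e^{\lambda s}W(y)$, with $W$ taking values in $\C^2$, leads to
\[
 \mathcal L_\lambda W:=(\lambda+J+\eps q\gamma-\eps y\partial_y)\big(Db(U)W\big)-\big(Da(U')W'\big)'.
\]

\section{The limiting matrix}\label{sec:matrix}

We begin with the algebra that selects the exponents. In this section $q,r\ge1$, and $m,\tilde m,B$ are evaluated at the unique point $z_*$ of the first quadrant with
\begin{equation}\label{eq:zstar}
 z_2=\sqrt\kappa\,z_1,\qquad (1+\kappa)|z|^{r-1}z_1z_2=1.
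\end{equation}
Define
\[
 A(\lambda):=\begin{pmatrix}-[m]&B\\(\lambda+J)P&-[\tilde m]\end{pmatrix},\qquad \omega:=\frac{(1+\kappa)m_1}{2}.
\]
We call $\{\Re\zeta=-\omega\}$ the \emph{critical line}.

\begin{lemma}\label{lem:split}
If $\Re\lambda>q$, then $A(\lambda)$ has two eigenvalues, counted with multiplicity, strictly on each side of the critical line.
\end{lemma}
\begin{proof}
Let $X=(w,g)$ solve $\dot X=A(\lambda)X$ and put $Q:=\Re\ip{w,g}$. Since $[m]^\top+[\tilde m]=2\omega I$,
\begin{equation}\label{eq:Q0}
 \dot Q+2\omega Q=\ip{Bg,g}+\Re\ip{(\lambda+J)Pw,w}\ge c|X|^2.
\end{equation}
So $e^{2\omega\tau}Q(\tau)$ increases strictly along non-zero solutions. This excludes eigenvalues on the critical line. It also makes $Q$ negative definite on the spectral subspace to the left of the line and positive definite on the one to the right. The form $Q$ has signature $(2,2)$, and the claim follows.
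\end{proof}

For $\Re\lambda>q$ we can therefore write
\[
 \det(\zeta-A(\lambda))=\Delta_-(\zeta,\lambda)\Delta_+(\zeta,\lambda),\qquad \Delta_\pm=\zeta^2-\sigma_\pm(\lambda)\zeta+\pi_\pm(\lambda),
\]
where the coefficients are holomorphic and $\Delta_-$ carries the two eigenvalues on the left. We abbreviate $\sigma:=\sigma_-$.

\begin{definition}
The pair $(q,r)$ is \emph{split} if $\sigma$ extends holomorphically to $\Hp$.
\end{definition}

For a split pair the whole factorization extends. Indeed, $\sigma_+=\tr A-\sigma$ extends, and comparing coefficients shows that $\pi_-+\pi_+$ and $\sigma_+\pi_-+\sigma_-\pi_+$ do. As $\sigma_+\not\equiv\sigma_-$, the functions $\pi_\pm$ extend meromorphically. They are products of eigenvalues, hence locally bounded, hence holomorphic.

We next examine the boundary point $\lambda=-i$. It corresponds to perturbations which do not rotate in the original variables.

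\begin{lemma}\label{lem:simple}
If $(q,r)\ne(1,1)$, then $\zeta_0:=-\kappa m_1-im_2$ is a simple eigenvalue of $A(-i)$.
\end{lemma}
\begin{proof}
Use the coordinates $w_\pm=w_1\pm iw_2$ and $g_\pm=g_1\pm ig_2$, in which $J$ acts as $\pm i$. The $g_+$-row of $(\zeta-A(-i))X=0$ reads $(\zeta-\zeta_0)g_+=0$. Thus $\zeta_0$ is an eigenvalue, and the other three are those of the restriction to $\{g_+=0\}$.

Let $\psi\in(0,\pi/2)$ be the polar angle of $z_*$ and let $\mu:=|z_*|^{r-1}$. Note that $1-\kappa-2i\sqrt\kappa=(1+\kappa)e^{-2i\psi}$. For $\zeta=\zeta_0+\Gamma$ the restricted equations are
\begin{equation}\label{eq:block}
\begin{aligned}
 \big(\Gamma+(1-\kappa)m_1\big)w_+&=\tfrac12\mu(r-1)e^{2i\psi}g_-,\\
 \big(\Gamma+(1+\kappa)m_1e^{-2i\psi}\big)w_-&=\tfrac12\mu(r+1)g_-,\\
 (2m_2+i\Gamma)g_-&=(q+1)w_-+(q-1)w_+ .
\end{aligned}
\end{equation}
Their determinant vanishes at $\Gamma=0$ exactly when
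\[
 4(1-\kappa)m_1m_2=\mu e^{2i\psi}\Big((q+1)(r+1)\frac{1-\kappa}{1+\kappa}+(q-1)(r-1)\Big).
\]
Since $e^{2i\psi}$ is not real, both sides must then be zero. This forces $q=r=1$.
\end{proof}

The eigenvalue $\zeta_0$ continues to a simple eigenvalue $\zeta_0(\lambda)$, holomorphic in a disc $D$ centered at $-i$. If $(q,r)\neq(1,1)$ is split, then one of the two functions $\Delta_\pm(\zeta_0(\lambda),\lambda)$ vanishes identically on $D\cap\Hp$ and the other has no zeros there. We say that the pair has \emph{type} $+$ or $-$ according to the one that vanishes.

\begin{lemma}\label{lem:closed}
The split pairs of either type form a relatively closed subset of $[1,\infty)^2\setminus\{(1,1)\}$.
\end{lemma}
\begin{proof}
Take a convergent sequence of split pairs of one type. The coefficients of $\Delta_\pm$ are locally uniformly bounded on $\Hp$, because the eigenvalues are. By Montel's theorem they converge along a subsequence. For large $\Re\lambda$ the limits are the factors belonging to the limit pair, which is therefore split. By Lemma~\ref{lem:simple}, the functions $\zeta_0(\lambda)$ converge on a fixed disc, so the type is preserved.
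\end{proof}

\begin{lemma}\label{lem:type}
Let $(q,r)$ be split and suppose that
\begin{equation}\label{eq:cond}
 \min\{q+1,r+1\}\sqrt\kappa<1+\kappa.
\end{equation}
Then its type is $+$ if $\kappa<1$, and $-$ if $\kappa>1$.
\end{lemma}
\begin{proof}
We claim that $A(\lambda)$ has no eigenvalue $\zeta=-\omega+i\nu$, $\nu\in\R$, when $\lambda=\alpha-i$ with $\alpha\ge0$. Put $K:=B^{-1}$ and $Z:=\frac12(1-\kappa)m_1I+m_2J$, so that $Z^\top Z=\omega^2I$. Eliminating $g$ from the eigenvalue equation would show that the matrix
\[
 (Z^\top-i\nu)K(Z+i\nu)+(\lambda+J)P=S-i\nu m_2(\tr K)J+(\lambda+J)P
\]
is singular. Here $S:=Z^\top KZ+\nu^2K$, and we used $JK+KJ=(\tr K)J$. The imaginary part of its determinant is
\begin{equation}\label{eq:im}
 -(S_{11}+qS_{22})-2q\alpha-(q+1)\nu m_2\tr K.
\end{equation}
Now $\tr S=(\omega^2+\nu^2)\tr K$, and the smaller eigenvalue of $K$ is $\tr K/(r+1)$. Hence
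\[
 S_{11}+qS_{22}\ge\max\{1,\kappa\}(\omega^2+\nu^2)\tr K.
\]
Condition \eqref{eq:cond} says that $(q+1)m_2<2\omega\max\{1,\kappa\}$. So \eqref{eq:im} is negative, which proves the claim.

By continuity, for all $\alpha>0$ the roots of $\Delta_-(\cdot,\alpha-i)$ lie to the left of the critical line and those of $\Delta_+(\cdot,\alpha-i)$ to the right. It remains to note that $\Re\zeta_0+\omega=\frac12(1-\kappa)m_1$.
\end{proof}

\begin{proposition}\label{prop:exponents}
The pairs $(q,r)\in(1,\infty)^2$ which are not split form an open set. Every $r>1$ and every $q>1$ occurs in such a pair. For each $c\in(0,1)$, the set contains $(r+c(r-1)^2,r)$ whenever $r>1$ is close enough to $1$.
\end{proposition}
\begin{proof}
Openness follows from Lemma~\ref{lem:closed}. Fix $r>1$. Condition \eqref{eq:cond} holds at $q=1$, where $\kappa<1$, and at $q=(r+1)^3-1$, where $\kappa=(r+1)^2$. If every pair on the segment between them were split, Lemmas~\ref{lem:closed} and~\ref{lem:type} would divide the segment into two disjoint non-empty closed sets. So some pair on it is not split, and by relative openness there is one with $q>1$. For fixed $q>1$, the same argument applies to the segment $1\le r\le(q+1)^3-1$.

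We turn to the last assertion. At $(q,r)=(1,1)$ the eigenvalues of $A(\lambda)$ are
\[
 -e^{i\pi/4}\pm\sqrt{\lambda+i},\qquad -e^{-i\pi/4}\pm\sqrt{\lambda-i}.
\]
Fix a small disc $D$ centered at $-i$. For $\lambda\in D$ and $(q,r)$ near $(1,1)$, exactly two eigenvalues lie near $-e^{i\pi/4}$. The square $d(\lambda)$ of their difference is holomorphic on $D$ and tends uniformly to $4(\lambda+i)$ as $(q,r)\to(1,1)$. Also $d(-i)=\Gamma^2$, where $\Gamma\to0$ is a value for which \eqref{eq:block} has a non-zero solution. Therefore $d$ has a simple zero
\[
 \lambda_*=-i-\tfrac14\Gamma^2(1+o(1)).
\]
Let $q=r+c(r-1)^2$ and $r\downarrow1$. The last two equations of \eqref{eq:block} show that $g_-\ne0$, so we take $g_-=1$. We have $m_1,m_2\to1/\sqrt2$, $\mu\to1$ and $e^{2i\psi}\to i$. Thus $w_-\to i/\sqrt2$ and $(q-1)w_+\to\sqrt2(1-i)$, and the first equation gives
\[
 \Gamma=\frac{(r-1)^2}{4\sqrt2}\big(2c-1+i+o(1)\big).
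\]
Since $|2c-1|<1$, it follows that $\lambda_*\in D\cap\Hp$ for $r$ near $1$.

Suppose that such a pair is split, and fix $\alpha_0>0$ with $\alpha_0-i\in D$. By comparison with $(1,1)$ and Lemma~\ref{lem:split}, no eigenvalue meets the critical line for $\lambda=\alpha-i$, $\alpha\ge\alpha_0$. At $\alpha=\alpha_0$ our two eigenvalues lie on opposite sides of it. Hence each factor $\Delta_\pm$ has exactly one root near $-e^{i\pi/4}$, first at $\alpha_0-i$ and then by continuity throughout $D\cap\Hp$. These roots are holomorphic, so $d$ is a square on $D\cap\Hp$. This contradicts the simple zero.
\end{proof}

\section{Rotating profiles}\label{sec:profile}

Fix $\gamma\ge1$. In this section only, we identify $\R^2$ with $\C$, so that $Jw=iw$ and $[z]w=zw$. The profile equation is invariant under $y\mapsto-y$, and we treat each half-line as $y\ge0$. Introduce the local length $\ell$ and the variables $\tau,h,z$ by
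\begin{equation}\label{eq:vars}
 \ell:=|U|^{-\delta},\qquad \tau:=\int_0^y\frac{\mathrm dy}{\ell},\qquad h:=\frac{\eps y}{\ell},\qquad a(U')=\ell\,z\,b(U).
\end{equation}
A dot denotes $\mathrm d/\mathrm d\tau$. Since $\delta(r+1)=qr-1$, the last relation is equivalent to $\dot U=mU$. The logarithmic derivatives of $b(U)$ and $\ell b(U)$ are then $Pm$ and $\tilde m$. So $\mathcal P(U)=0$ becomes $\dot z=i+\eps q\gamma-z\tilde m-hPm$, and we arrive at
\begin{equation}\label{eq:ode}
\begin{aligned}
 \dot z_1&=\eps q\gamma+|z|^{r-1}\big(z_2^2-\kappa z_1^2-qhz_1\big),\\
 \dot z_2&=1-|z|^{r-1}\big((1+\kappa)z_1+h\big)z_2,\\
 \dot h&=\eps+\delta m_1h.
\end{aligned}
\end{equation}
For $\eps=h=0$, the only equilibrium in the closed first quadrant is the point $z_*$ of \eqref{eq:zstar}.

\begin{lemma}\label{lem:bounds}
There is $\eta>0$ such that, for all small $\eps\ge0$, the two solutions of \eqref{eq:ode} with $z(0)=\pm\eta$ and $h(0)=0$ exist on $[0,\infty)$, have $z_1,z_2>0$ for $\tau\ge1$, and satisfy
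\begin{equation}\label{eq:bounds}
 c\le(1+h)|m|\le C,\qquad |\dot h|\le C.
\end{equation}
The constants do not depend on $\eps$.
\end{lemma}
\begin{proof}
Both equations for $z$ have the form $\dot z_j=f_j-k_jz_j$ with $f_j\ge0$. So the closed and the open first quadrant are forward invariant, and $h\ge0$. In the quadrant, write $z=|z|e^{i\varphi}$. Then
\[
 \frac{\mathrm d|z|}{\mathrm d\tau}=\sin\varphi+\eps q\gamma\cos\varphi-\kappa|z|^{r+1}\cos\varphi-h|z|^r(q\cos^2\varphi+\sin^2\varphi).
\]
For $\eps q\gamma\le1$, the function $Y:=|z|-z_1/(2q)\approx|z|$ therefore satisfies
\begin{equation}\label{eq:Y}
 \dot Y\le2-\Big(\frac{\kappa\cos\varphi}2+\frac{\sin^2\varphi}{2q}\Big)|z|^{r+1}-\frac h2|z|^r\le2-c(Y+h)Y^r.
\end{equation}
Hence a solution which enters the quadrant is global and has bounded $z$.

The solution with $\eps=0$ and $z(0)=h(0)=0$ lies in the open quadrant at $\tau=1$. By continuous dependence so do those with $z(0)=\pm\eta$, if $\eta$ and $\eps$ are small. Fix such an $\eta$. These solutions avoid $z=0$, since $z_2>0$ for $\tau>0$. By compactness, \eqref{eq:bounds} holds on $[0,1]$, and $h\le C\eps$ there.

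For $\tau\ge1$, \eqref{eq:Y} gives $Y\le C$. The function $\Psi:=hY^r$ satisfies
\[
 \dot\Psi\le Y^{r-1}\big((1+C\Psi)Y-rh(c\Psi-2)\big).
\]
As $h\ge\Psi/C$, this is negative for large $\Psi$. The upper bounds follow. Finally, $\Sigma:=z_1+z_2\approx|z|$ satisfies $\dot\Sigma\ge1-C(1+h)\Sigma^r$, and $h$ is non-decreasing. So $(1+h)\Sigma^r$ increases whenever it is less than $1/C$. This gives the lower bound.
\end{proof}

\begin{proposition}\label{prop:profile}
For small $\eps>0$, these two solutions define a smooth profile $U$ on $\R$ with
\[
 |U|\approx(1+|y|)^\gamma,\qquad |U'|\approx(1+|y|)^{\gamma-1},\qquad \lim_{y\to\pm\infty}\frac{U(y)}{|y|^{\gamma+i/\eps}}=c_\pm\ne0.
\]
All derivatives of $U$ grow at most polynomially, and $c|y|\le\tau\le C(1+|y|)^{1+\gamma\delta}$ on each half-line. Here the constants may depend on $\eps$.
\end{proposition}
\begin{proof}
Set $U:=\exp\int_0^\tau m$, $\ell:=|U|^{-\delta}$ and $y:=\int_0^\tau\ell$. The derivative of $h\ell$ is $\eps\ell$, so \eqref{eq:vars} holds. For $\tau\ge1$ we have $\eps(\tau-1)<h\le C\tau$. Since $\dot y/y=\eps/h$, it follows that $y\to\infty$. We use $z(0)=\eta$ for $y\ge0$, and the reflection of the solution with $z(0)=-\eta$ for $y\le0$. Both halves have $U(0)=1$ and $U'(0)=\eta^r$. The profile equation is a smooth second order system where $U,U'\ne0$, so they join smoothly.

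Put $\beta:=i+\eps(q\gamma+1)$ and $F:=a(U')+\eps yb(U)=\ell(z+h)b(U)$. The profile equation says $F'=\beta b(U)$. Hence
\[
 \frac{\mathrm d}{\mathrm d\tau}\log\big(Fy^{-\beta/\eps}\big)=\frac\beta{z+h}-\frac\beta h=O(h^{-2}),
\]
which is integrable at infinity. As $b(U)=F/(\eps y(1+z/h))$, we obtain the limits $c_\pm$ and the estimate for $|U|$. By \eqref{eq:bounds}, $|U'|/|U|=|m|/\ell\approx(\ell+\eps y)^{-1}$, which gives the estimate for $|U'|$. The bounds on $\tau$ follow from its definition. The higher derivatives are estimated by solving the equation for $U''$ and differentiating.
\end{proof}

Given $h_0\ge1$, each of the two solutions reaches $h=h_0$ at a unique time $\tau_\eps$. When we need to distinguish the half-lines, we write $\tau_\eps^\pm$.

\begin{lemma}\label{lem:plateau}
Fix $h_0\ge1$ and $\alpha\in(0,1)$. As $\eps\downarrow0$, we have $\tau_\eps\to\infty$ and
\[
 (z,h)(\alpha\tau_\eps+\cdot)\to(z_*,0)\quad\text{locally uniformly on }\R.
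\]
\end{lemma}
\begin{proof}
The first claim follows from $\dot h\le\eps+Ch$. Next, $\int_\tau^{\tau+1}m_1\ge c(h_0)>0$ for $1\le\tau\le\tau_\eps-1$. Otherwise a limit of translates would solve \eqref{eq:ode} on a unit interval with $z_1\equiv0$ and $z_2>0$, contradicting the first equation. The third equation now gives $h(\tau)\le Ce^{-c(\tau_\eps-\tau)}$ on $[1,\tau_\eps]$. Thus $h\to0$ uniformly on $[0,\alpha'\tau_\eps]$ for every $\alpha'<1$. On this interval $z$ solves, up to a uniformly small error, the planar system obtained by setting $\eps=h=0$.

The Jacobian of the planar system at $z_*$ has the sign pattern $\left(\begin{smallmatrix}-&+\\-&-\end{smallmatrix}\right)$. Its trace is negative and its determinant is positive, so $z_*$ is a hyperbolic sink. After multiplication by $|z|^{1-r}$, the planar vector field has divergence
\[
 -(1+3\kappa)z_1-(r-1)|z|^{-r-1}z_2<0
\]
in the open quadrant. By Dulac's criterion and the Poincar\'e--Bendixson theorem, the two unperturbed orbits converge to $z_*$. By continuous dependence, the perturbed orbits enter any given small sublevel set of a quadratic Lyapunov function for $z_*$ at a time independent of $\eps$. For small $\eps$ they cannot leave it before time $\alpha'\tau_\eps$. Taking $\alpha'>\alpha$ finishes the proof.
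\end{proof}

\section{An unstable eigenvalue}

We now write $\mathcal L_\lambda W=f$ in the variables of Section~\ref{sec:profile}. On each half-line, reflected if necessary, define $w,g\in\C^2$ by
\[
 W=[U]w,\qquad Da(U')W'+\eps yDb(U)W=\ell\,[b(U)]g.
\]
By homogeneity and rotation invariance, $Db(U)[U]=[b(U)]P$ and $Da(U')^{-1}\ell[b(U)]=\ell^{-1}[U]B$. The equation becomes
\begin{equation}\label{eq:lin}
\begin{aligned}
 \dot w&=-[m]w+B(g-hPw),\\
 \dot g&=-[\tilde m]g+\big(\lambda+\eps(q\gamma+1)+J\big)Pw-[b(U)]^{-1}f.
\end{aligned}
\end{equation}
Denote its matrix by $A_\eps(\tau,\lambda)$. For $\eps=h=0$ and $z=z_*$ it equals $A(\lambda)$. Two half-line solutions form a solution on $\R$ exactly when their values at $\tau=0$ are related by $\mathcal R(w,g):=(w,-g)$.

We call a solution \emph{decaying} if $|w|+|g|/h=O(e^{-\tau})$ as $\tau\to\infty$. We call $\lambda$ an \emph{eigenvalue} if $\mathcal L_\lambda W=0$ has a non-zero solution which decays on both half-lines.

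\begin{lemma}\label{lem:decay}
For every $R>0$ there is $h_0\ge1$, independent of $\eps$, with the following property. If $|\lambda|<R$, $w_0\in\C^2$ and $f=O(e^{-\tau})$, then \eqref{eq:lin} has a unique decaying solution with $w(\tau_\eps)=w_0$. For $f=0$ it is holomorphic in $\lambda$, and $|g(\tau_\eps)|\le C(R)|w_0|$.
\end{lemma}
\begin{proof}
Put $G:=g/h$. By \eqref{eq:bounds}, for $\tau\ge\tau_\eps$ the system has the form
\[
 \dot w=-([m]+hBP)w+hBG,\qquad \dot G=E(\tau,\lambda)(w,G)+\tilde f,
\]
where $|E|\le C(1+R)/h_0$ and $\tilde f=O(e^{-\tau})$. The eigenvalues of $hB$ are comparable to $h^{1/r}$, and $|m|\le C/h$. Let $\Phi$ be the propagator of $\dot w=-([m]+hBP)w$. Differentiating $\ip{Pw,w}$ shows that, for large $h_0$,
\[
 |\Phi(\tau,\tau')|\le C\exp\Big(-c\int_{\tau'}^\tau h^{1/r}\Big),\qquad\tau\ge\tau'\ge\tau_\eps.
\]
The decaying solutions with $w(\tau_\eps)=w_0$ are the solutions of
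\[
 w(\tau)=\Phi(\tau,\tau_\eps)w_0+\int_{\tau_\eps}^\tau\Phi(\tau,\cdot)\,hBG,\qquad G(\tau)=-\int_\tau^\infty\big(E(w,G)+\tilde f\big)
\]
for which the norm $\|\cdot\|:=\sup_{\tau\ge\tau_\eps}e^{\tau-\tau_\eps}|\cdot|$ is finite. If $ch_0^{1/r}\ge2$, the two right-hand sides have norms at most
\[
 C\big(|w_0|+\|G\|\big)\qquad\text{and}\qquad \frac{C(1+R)}{h_0}\big(\|w\|+\|G\|\big)+\|\tilde f\|.
\]
For large $h_0$, substituting the first equation into the second gives a contraction for $G$ which depends holomorphically on $\lambda$. All assertions follow.
\end{proof}

Let $X_1^\pm,X_2^\pm$ be the decaying solutions on the two half-lines for which $f=0$ and $w_0$ runs through the standard basis. Put $\Xi^\pm:=X_1^\pm\wedge X_2^\pm$, and let $\mathcal V^\pm(\tau)\subset\C^4$ be the plane spanned by $X_1^\pm(\tau),X_2^\pm(\tau)$. The eigenvalues in $|\lambda|<R$ are the zeros of the Evans function
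\[
 \mathcal E_\eps(\lambda):=\det\big(X_1^+,X_2^+,\mathcal RX_1^-,\mathcal RX_2^-\big)\big|_{\tau=0}.
\]
We have $1\le|\Xi^\pm(\tau_\eps^\pm)|\le C(R)$, and $|A_\eps|\le C(R)$ on $[0,\tau^\pm_\eps+1]$. Consequently
\begin{equation}\label{eq:upper}
 \log|\mathcal E_\eps(\lambda)|\le C(R)(\tau_\eps^++\tau_\eps^-),\qquad|\lambda|<R.
\end{equation}
For large $\Re\lambda$ we can compute the exact rate.

\begin{lemma}\label{lem:rate}
There is $\Lambda>q$, independent of $\eps$ and $R$, such that no eigenvalue has $\Re\lambda>\Lambda$. If $\Re\lambda>\Lambda$ and $|\lambda|<R$, then
\[
 \lim_{\eps\downarrow0}\frac{\log|\mathcal E_\eps(\lambda)|}{\tau_\eps^++\tau_\eps^-}=-\Re\sigma(\lambda).
\]
\end{lemma}
\begin{proof}
For a solution $X=(w,g)$ with $f=0$, put $\hat g:=g-hPw$ and $Q:=\Re\ip{w,g}-\frac h2\ip{Pw,w}$. Using $[m]^\top+[\tilde m]=(1+\kappa)m_1I$, we compute
\begin{align*}
 \dot Q+(1+\kappa)m_1Q&=\ip{B\hat g,\hat g}+\big(\Re\lambda+\eps(q\gamma+1)-\tfrac12\dot h\big)\ip{Pw,w}\\
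 &\quad+\Re\ip{JPw,w}+h\Re\ip{[m]w,Pw}.
\end{align*}
By \eqref{eq:bounds}, there is $\Lambda>q$ such that for $\Re\lambda>\Lambda$
\[
 \frac{\mathrm d}{\mathrm d\tau}\big(|U|^{1+\kappa}Q\big)\ge|U|^{1+\kappa}\big(\ip{B\hat g,\hat g}+|w|^2\big).
\]
If $X$ decays, then $|U|^{1+\kappa}Q\to0$ at infinity by Proposition~\ref{prop:profile}. We integrate from $\tau$ to $\infty$ and keep only the contribution of $[\tau,\tau+1]$. Since $A_\eps$, $B^{-1}$ and $h$ are bounded by $C(R)$ on $[0,\tau_\eps+1]$, this gives
\begin{equation}\label{eq:cone}
 Q\le-c(R)|X|^2\quad\text{on }\mathcal V^\pm(\tau),\qquad0\le\tau\le\tau_\eps^\pm.
\end{equation}
At $\tau=0$ the map $\mathcal R$ reverses the sign of $Q$. So the planes $\mathcal V^+(0)$ and $\mathcal R\mathcal V^-(0)$ are transversal, uniformly in $\eps$. Thus $\lambda$ is not an eigenvalue, and
\[
 |\mathcal E_\eps(\lambda)|\approx|\Xi^+(0)|\,|\Xi^-(0)|.
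\]

Consider one half-line and let $\Pi(\tau)$ be the orthogonal projection onto $\mathcal V(\tau)$. By Liouville's formula,
\[
 \frac1{\tau_\eps}\log\frac{|\Xi(\tau_\eps)|}{|\Xi(0)|}=\int_0^1\Re\tr(\Pi A_\eps)(\alpha\tau_\eps)\dd\alpha.
\]
Fix $\alpha\in(0,1)$, and let $\mathcal V_0$ be a limit point of $\mathcal V(\alpha\tau_\eps)$ as $\eps\downarrow0$. By Lemma~\ref{lem:plateau} and \eqref{eq:cone}, the form $\Re\ip{w,g}$ is non-positive on $e^{\tau A(\lambda)}\mathcal V_0$ for all $\tau\ge0$. Then \eqref{eq:Q0} shows that $e^{\omega\tau}e^{\tau A(\lambda)}X$ is square integrable on $(0,\infty)$ for every $X\in\mathcal V_0$. So $\mathcal V_0$ is the spectral subspace of $A(\lambda)$ to the left of the critical line. The integrand therefore tends to $\Re\sigma(\lambda)$, and dominated convergence completes the proof.
\end{proof}

\begin{proposition}\label{prop:unstable}
If $(q,r)$ is not split, then for every sufficiently small $\eps>0$ there is an eigenvalue in $\Hp$.
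\end{proposition}
\begin{proof}
Suppose that there is none along a sequence $\eps\downarrow0$, and fix $R>\Lambda$. The functions $(\tau_\eps^++\tau_\eps^-)^{-1}\log|\mathcal E_\eps|$ are then harmonic in the half-disc $\Hp\cap\{|\lambda|<R\}$. They are uniformly bounded above by \eqref{eq:upper}, and they converge to $-\Re\sigma$ where $\Re\lambda>\Lambda$. By Harnack's inequality, a subsequence converges to a harmonic function in the whole half-disc. The half-disc is simply connected, so $\sigma$ extends holomorphically to it. As $R$ is arbitrary, $(q,r)$ is split, a contradiction.
\end{proof}

\section{Approximate solutions and error terms}

From now on $(q,r)$ is not split and $\eps$ is fixed as in Proposition~\ref{prop:unstable}. Constants may depend on $\eps$. The real parts of the eigenvalues have a finite positive supremum. We choose an eigenvalue $\lambda$ for which $2\Re\lambda$ exceeds this supremum, and an eigenfunction $W$ with $\Re W\not\equiv0$.

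For $k=1,2$, let $\mathcal D_k$ consist of the smooth functions on $\R$ which, together with each derivative, are bounded by a polynomial in $|y|$ times $e^{-k\tau}$. By Proposition~\ref{prop:profile} and the differential equation, $W\in\mathcal D_1$. Moreover,
\begin{equation}\label{eq:solve}
 \mathcal D_2\subset\mathcal L_{\lambda'}(\mathcal D_1)\qquad\text{whenever }\Re\lambda'\ge2\Re\lambda.
\end{equation}
Indeed, Lemma~\ref{lem:decay} provides a decaying solution on each half-line. Since $\lambda'$ is not an eigenvalue, their mismatch at the origin can be removed by adding decaying solutions of the homogeneous equation. The derivatives are again estimated from the equation.

\begin{lemma}\label{lem:approx}
For every integer $M\ge3$ there are $s_0<0$ and smooth maps $V_\vartheta:\R\times(-\infty,s_0]\to\R^2$, $\vartheta\in[0,1]$, such that, uniformly in $y$,
\begin{equation}\label{eq:expansion}
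 V_\vartheta=U+2\vartheta\Re(e^{\lambda s}W)+O(e^{2s\Re\lambda}),\qquad \mathcal P(V_\vartheta)=O(e^{Ms\Re\lambda}).
\end{equation}
The maps $v_\vartheta$ given by \eqref{eq:sim} satisfy
\begin{equation}\label{eq:v}
 |v_\vartheta|\approx(\rho+|x_1|)^\gamma,\qquad|Dv_\vartheta|\approx(\rho+|x_1|)^{\gamma-1},\qquad\rho^\theta|\partial_tv_\vartheta|\le C_0|v_\vartheta|,
\end{equation}
where $C_0$ is independent of $M$. As $t\downarrow0$, they all converge pointwise to
\[
 v_0(x):=|x_1|^\gamma\exp\big(\eps^{-1}\log|x_1|\,J\big)c_\pm\qquad(\pm x_1>0),
\]
extended by zero to $x_1=0$.
\end{lemma}
\begin{proof}
We look for
\[
 V_\vartheta=U+\sum_{1\le j+k\le M}\xi^j\bar\xi^kW_{jk},\qquad\xi=\vartheta e^{\lambda s},
\]
with $W_{jk}\in\mathcal D_1$, $W_{kj}=\overline{W_{jk}}$ and $W_{10}=W$. On such expressions $\partial_s=\lambda\xi\partial_\xi+\bar\lambda\bar\xi\partial_{\bar\xi}$. Since $|U|$ and $|U'|$ are bounded away from zero, $\mathcal P(V_\vartheta)$ is a smooth function of $y\in\R$ and small $\xi\in\C$. Its Taylor coefficients in $(\xi,\bar\xi)$ of orders zero and one vanish. For $2\le j+k\le M$, the coefficient of $\xi^j\bar\xi^k$ is
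\[
 \mathcal L_{j\lambda+k\bar\lambda}W_{jk}+f_{jk}.
\]
Each term of $f_{jk}$ contains at least two factors which are derivatives, possibly of order zero, of functions $W_{j'k'}$ with $j'+k'<j+k$. The other factors and their derivatives grow at most polynomially. Thus $f_{jk}\in\mathcal D_2$, and by \eqref{eq:solve} we can make these coefficients vanish inductively. The conjugation symmetry can be kept because $f_{kj}=\overline{f_{jk}}$.

Every $(\xi,\bar\xi)$-derivative of $\mathcal P(V_\vartheta)$ of positive order is bounded uniformly in $y$, since each of its terms contains a rapidly decaying factor. Taylor's theorem gives \eqref{eq:expansion}. For $s_0$ sufficiently negative we also have
\[
 |V_\vartheta-U|\le\tfrac12|U|,\qquad|\partial_yV_\vartheta-U'|\le\tfrac12|U'|,\qquad|\partial_sV_\vartheta|\le|U|.
\]
The remaining claims follow from Proposition~\ref{prop:profile} and the identity
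\[
 \rho^\theta\partial_tv_\vartheta=\rho^\gamma e^{sJ}(\partial_s+J+\eps\gamma-\eps y\partial_y)V_\vartheta.\qedhere
\]
\end{proof}

The maps $v_\vartheta$ do not vanish on $\partial\Om$, so we compare them with true solutions only locally. After a translation, $0\in\Om$. Fix $\chi,\chi_0\in C_0^\infty(\Om;[0,1])$ with $\chi=1$ near $0$ and $\chi_0=1$ on the support of $\chi$, and set
\[
 u_0:=\chi_0v_0.
\]
The cutoff produces an error term in \eqref{eq:dH}. We absorb it into the monotonicity term, as is done for the spatial error in \cite[Lemma~4.2]{AP}.

\begin{proposition}\label{prop:shadow}
Let $L>0$. If $M$ is large enough, then for each $\vartheta\in[0,1]$ there is a strong solution $u_\vartheta:\Om_T\to\R^2$ with initial value $u_0$ such that
\[
 \int_\Om\chi^M|u_\vartheta-v_\vartheta|^{q+1}(x,t)\dd x\le Ce^{Ls}
\]
for all small $t>0$, where $s$ and $t$ are related by \eqref{eq:sim}.
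\end{proposition}
\begin{proof}
Write $v=v_\vartheta$. Take a small $t_1>0$, corresponding to $s_1<s_0$. Let $u$ be the solution from Lemma~\ref{lem:exist} on $\Om\times(t_1,t_1+T)$ with $u(t_1)=\chi_0v(t_1)$. By \eqref{eq:v}, these initial values are bounded in $W^{1,\infty}$ uniformly in $t_1$. Hence $u$, $v$ and $H=H(u,v)$ are uniformly bounded on $\Om$. Put
\[
 \mathcal I(s):=\int_\Om\chi^MH\dd x,\qquad\text{so that }\mathcal I(s_1)=0.
\]
The function $H$ is $C^1$ in the variables $(b(u),v)$, so \eqref{eq:dH} holds almost everywhere. We multiply it by $\rho^\theta\chi^M$ and integrate over $\Om$. Using the equation for $u$, together with \eqref{eq:P}, Lemma~\ref{lem:approx} and \eqref{eq:alg2}, we obtain
\begin{align*}
 \mathcal I'(s)\le{}&-\rho^\theta\int_\Om\chi^M\big(a(Du)-a(Dv)\big)\cdot(Du-Dv)\dd x\\
 &+M\rho^\theta\int_\Om\chi^{M-1}|\nabla\chi|\,|a(Du)-a(Dv)|\,|u-v|\dd x\\
 &+C_1\mathcal I(s)+Ce^{Ms\Re\lambda}.
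\end{align*}
Here $C_1$ depends only on $q$ and $C_0$, and in particular not on $M$. The constants $C$ may depend on $M$, but not on $t_1$.

By \eqref{eq:alg3} and Young's inequality, the sum of the first two terms is at most
\[
 C\int_\Om\chi^{M-2}\rho^\theta|Dv|^{p-2}|u-v|^2\dd x.
\]
Since $p<2$ and $q>1$, \eqref{eq:v} gives
\[
 \rho^\theta|Dv|^{p-2}|v|^{1-q}\le C\rho^{\theta+(\gamma-1)(p-2)-\gamma(q-1)}=C\rho^2.
\]
By \eqref{eq:alg1} and Young's inequality once more, that sum is therefore bounded by
\[
 C\int_\Om\rho^2\chi^{M-2}H\dd x\le\int_\Om(\chi^M+C\rho^M)H\dd x\le\mathcal I(s)+C\rho^M.
\]
We may assume $L>C_1+1$. Choose $M$ with $M\min\{\eps,\Re\lambda\}\ge L$. Then $\mathcal I'\le(C_1+1)\mathcal I+Ce^{Ls}$, and Gronwall's lemma yields $\mathcal I(s)\le Ce^{Ls}$ for $s_1\le s\le s_0$ and $t\le T$, uniformly in $t_1$.

Now let $t_1\downarrow0$. By Lemma~\ref{lem:exist}, a sequence of the translates $u(\cdot,t_1+\cdot)$ converges almost everywhere to a strong solution $u_\vartheta$ with initial value $u_0$. Since $H\ge c|u-v|^{q+1}$, the estimate follows for almost every small $t$. It holds for every small $t$ by the continuity of $b(u_\vartheta)$ in $L^2$.
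\end{proof}

\section{Non-uniqueness}

We can now state and prove the main result.

\begin{theorem}[Non-uniqueness]\label{thm:main}
There is an open set $\mathcal N\subset(1,2)\times(1,\infty)$ with the following properties.
\begin{enumerate}
\item For every $p\in(1,2)$ there is $q$ with $(p,q)\in\mathcal N$, and for every $q>1$ there is $p$ with $(p,q)\in\mathcal N$.
\item For every $c\in(0,1)$ and all $p<2$ close enough to $2$, the set $\mathcal N$ contains the pair $(p,q)$ with
\[
 q=\frac1{p-1}+c\Big(\frac{2-p}{p-1}\Big)^2.
\]
\item Let $(p,q)\in\mathcal N$, $n\ge1$, $N\ge2$, $k\in\mathbb N$ and $T>0$, and let $\Om\subset\R^n$ be a non-empty bounded open set. Then there is $u_0\in C^k_0(\Om;\R^N)$ for which \eqref{PDE} has a family $(u_\vartheta)_{\vartheta\in[0,1]}$ of strong solutions with initial value $u_0$ and zero lateral values. No two of them agree on any time interval $(0,t)$.
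\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal N$ consist of the pairs $(p,q)\in(1,2)\times(1,\infty)$ for which $(q,1/(p-1))$ is not split. Proposition~\ref{prop:exponents} shows that $\mathcal N$ is open and gives (1) and (2).

In (3) we may assume $N=2$, since further components can be taken to be zero. Choose $\gamma=k+1$, so that $u_0=\chi_0v_0$ belongs to $C_0^k(\Om;\R^2)$. Apply Proposition~\ref{prop:shadow} with
\[
 L>L_0:=\eps+(q+1)(\eps\gamma+\Re\lambda).
\]
Let $\vartheta\ne\vartheta'$, and let $s\to-\infty$ along a sequence on which $e^{\lambda s}$ is real and positive. Choose a compact interval of positive length on which $\Re W$ does not vanish. For $y$ in this interval, \eqref{eq:expansion} eventually gives $|V_\vartheta-V_{\vartheta'}|\ge ce^{s\Re\lambda}$. The corresponding points $x$ with $\chi(x)=1$ form a set of measure at least $c\rho$. Hence
\[
 \int_\Om\chi^M|v_\vartheta-v_{\vartheta'}|^{q+1}\dd x\ge c\rho\big(\rho^\gamma e^{s\Re\lambda}\big)^{q+1}=ce^{L_0s}.
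\]
If $u_\vartheta=u_{\vartheta'}$ near $t=0$, then Proposition~\ref{prop:shadow} bounds the left-hand side by $Ce^{Ls}$. This is impossible as $s\to-\infty$.
\end{proof}

\appendix

\section{Existence and compactness}

The following lemma rests on the classical implicit time scheme, cf.\ \cite{AL,SSSS}. We include the proof, which is short for bounded data and $q>1$.

\begin{lemma}\label{lem:exist}
Every $u_0\in L^\infty\cap W_0^{1,p}(\Om;\R^N)$ is the initial value of a strong solution with
\begin{gather*}
 \|u\|_\infty\le\|u_0\|_\infty,\qquad\operatorname*{ess\,sup}_t\|Du(t)\|_p\le\|Du_0\|_p,\\
 \|\partial_tb(u)\|^2_{L^2(\Om_T)}\le C\|u_0\|_\infty^{q-1}\|Du_0\|_p^p.
\end{gather*}
If a sequence of initial values is bounded in $L^\infty\cap W_0^{1,p}$ and converges almost everywhere, then a subsequence of these solutions converges almost everywhere to a strong solution with the limiting initial value.
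\end{lemma}
\begin{proof}
We start with the second claim. The maps $b(u_j)$ are bounded in $W^{1,p}(\Om_T)$. So a subsequence of $u_j$ converges almost everywhere, and in $L^2$ by boundedness. Testing the difference of two equations with $u_j-u_k$ gives
\[
 \iint_{\Om_T}\big(a(Du_j)-a(Du_k)\big)\cdot(Du_j-Du_k)\dd x\dd t\le C\|u_j-u_k\|_{L^2(\Om_T)}\to0.
\]
By \eqref{eq:alg0} and H\"older's inequality, $Du_j$ converges in $L^p$. The equation therefore passes to the limit. So does the initial condition, since $b(u_j)$ converges weakly in $H^1(0,T;L^2)$.

For existence, fix a step $\Delta t>0$ and put $u^0:=u_0$. Let $u^j$ be the unique minimizer of
\[
 \int_\Om\frac{\Delta t}p|Du|^p+\frac{|u|^{q+1}}{q+1}-b(u^{j-1})\cdot u\dd x
\]
in $W_0^{1,p}\cap L^{q+1}$. If $|u^{j-1}|\le\|u_0\|_\infty$, then composing with the projection onto the ball of radius $\|u_0\|_\infty$ does not increase this functional. Hence $|u^j|\le\|u_0\|_\infty$ for all $j$. The Euler--Lagrange equation is $b(u^j)-b(u^{j-1})=\Delta t\,\div a(Du^j)$. Testing it with $u^j-u^{j-1}$ and summing yields
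\[
 \frac1p\|Du^l\|_p^p+\frac1{\Delta t}\sum_{j=1}^l\int_\Om\big(b(u^j)-b(u^{j-1})\big)\cdot(u^j-u^{j-1})\dd x\le\frac1p\|Du_0\|_p^p.
\]
By \eqref{eq:alg0}, the time derivative of the piecewise affine interpolation of $b(u^j)$ obeys the asserted $L^2$ bound. This interpolation is bounded in $W^{1,p}(\Om_T)$ and differs from the piecewise constant one by $O(\Delta t)$ in $L^2$. The argument of the first paragraph now applies as $\Delta t\downarrow0$.
\end{proof}

\section{Algebraic inequalities}

For $\mu>0$ and $F(\xi):=|\xi|^{\mu-1}\xi$ on a Euclidean space, we have the standard estimates
\begin{equation}\label{eq:alg0}
\begin{aligned}
 |F(\xi)-F(\xi')|&\approx(|\xi|+|\xi'|)^{\mu-1}|\xi-\xi'|,\\
 \big(F(\xi)-F(\xi')\big)\cdot(\xi-\xi')&\approx(|\xi|+|\xi'|)^{\mu-1}|\xi-\xi'|^2.
\end{aligned}
\end{equation}
They follow by integrating $DF$ along the segment from $\xi'$ to $\xi$; see \cite[Lemma~8.3]{Giusti}.

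\begin{lemma}
Let $1<p<2$ and $q>1$, and let $H$ be as in \eqref{eq:H}. For $v\ne0$ and $\xi'\ne0$,
\begin{gather}
 H(u,v)\approx(|u|+|v|)^{q-1}|u-v|^2,\label{eq:alg1}\\
 |v|\,\big|b(u)-b(v)-Db(v)(u-v)\big|\le CH(u,v),\label{eq:alg2}\\
 |a(\xi)-a(\xi')|^2\le C|\xi'|^{p-2}\big(a(\xi)-a(\xi')\big)\cdot(\xi-\xi').\label{eq:alg3}
\end{gather}
The constants depend only on $p$ and $q$.
\end{lemma}
\begin{proof}
We have $H(u,v)=\int_0^1\big(b(u+\alpha(v-u))-b(u)\big)\cdot(v-u)\dd\alpha$, so \eqref{eq:alg1} follows from \eqref{eq:alg0}. If $|u-v|\le|v|/2$, Taylor's theorem bounds the left-hand side of \eqref{eq:alg2} by $C|v|^{q-1}|u-v|^2$. Otherwise $|u|+|v|\le5|u-v|$, and it is bounded by $C|u-v|^{q+1}$. In both cases \eqref{eq:alg1} applies. Finally, \eqref{eq:alg3} follows from \eqref{eq:alg0} and $(|\xi|+|\xi'|)^{p-2}\le|\xi'|^{p-2}$.
\end{proof}

\end{document}
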